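\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}

\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\K{\mathcal K}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{On the absolute continuity of spectra for Harper operators on hyperbolic lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the Harper operator on the fundamental group of any closed orientable surface of genus at least two, and for every magnetic flux, we show that the spectrum is a single interval and is purely absolutely continuous. Thus the Ten Martini problem for this operator has a negative answer in every hyperbolic genus. The same conclusion holds on all regular tilings $\{p,q\}$ with $p,q\ge8$.
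\end{abstract}

\section{Introduction and main result}

At irrational flux, Harper's operator on $\Z^2$ is known \cite{La,AK,AJ} to have a Cantor spectrum of measure zero. The group $\Z^2$ is the surface group of genus one, and the operator makes sense in every genus \cite{Su}. In their work on the quantum Hall effect in the hyperbolic plane, Carey, Hannabuss, Mathai and McCann \cite{CHMM}, and then Marcolli and Mathai \cite{MM}, obtained a band structure at rational flux and posed hyperbolic versions of the Ten Martini problem: does irrational flux again produce Cantor spectrum? We settle this question for the Harper operator, and determine its spectral type.

Let $X$ be the graph of the tiling $\{p,q\}$ of the oriented hyperbolic plane by regular $p$-gons, with $q$ of them at each vertex. A vector potential is a real function $A(x,y)=-A(y,x)$ on the oriented edges. It defines the bounded self-adjoint operator
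\[
(H^A\psi)(x):=\sum_{y\sim x}e^{iA(x,y)}\psi(y),\qquad \psi\in\ell^2(X).
\]

There are two obstacles. Gap labelling restricts the possible gaps but does not determine the spectral measure (see \cite{Ra} for a recent discussion), and at irrational flux the allowed labels are dense. Also, $X$ has one end, so there is no evident analogue of the finite algebraic systems that govern Green functions on trees.

Our method resembles that of Athmouni, M\u antoiu and Purice \cite{AMP}. They place a whole family of magnetic fields in one $L^1$-type algebra whose norm ignores the magnetic phases. They construct the resolvent in this algebra for all the fields at once, starting from an explicit approximate inverse, and read the spectral information from the resulting continuous section. This cannot be done on all of $X$: near the spectrum the resolvent decays far too slowly to compensate for the growth of the spheres. We cut $X$ into lines, and study the compression of a resolvent to a line, for all fluxes at once as in \cite{AMP}. Such a compression remains summable up to the spectrum, and even on a second sheet beyond it.

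We make two assumptions.

\begin{hypothesis}\label{hyp-X}
The integers $p$ and $q$ satisfy $p\ge8$ and $q\ge8$.
\end{hypothesis}

\begin{hypothesis}\label{hyp-A}
The sum of $A$ along the positively oriented boundary of every face equals the same number $\theta\in\T:=\R/2\pi\Z$.
\end{hypothesis}

Since the plane is simply connected, $\theta$ determines $H^A$ up to a gauge transformation, and we write $H_\theta$. Since orientation-preserving symmetries act transitively on the vertices, all the vectors $\delta_x$ have the same spectral measure $\mu_\theta$, the density of states.

\begin{theorem}\label{main}
Assume Hypotheses \ref{hyp-X} and \ref{hyp-A}. For every $\theta\in\T$ the spectrum of $H_\theta$ is an interval $[E_-(\theta),E_+(\theta)]$ and is purely absolutely continuous. On this interval
\begin{equation}\label{density}
d\mu_\theta(E)=\sqrt{(E_+-E)(E-E_-)}\;a_\theta(E)\,dE,
\end{equation}
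where $a_\theta$ is strictly positive and real analytic on the closed interval. The edges are continuous in $\theta$ and satisfy $|E_\pm(\theta)\mp2\sqrt{q-1}|\le0.03\sqrt{q-1}$.
\end{theorem}

The Cayley graph of $\Gamma_g=\langle a_1,b_1,\dots,a_g,b_g\mid\prod_j[a_j,b_j]\rangle$ is the graph of $\{4g,4g\}$. In the regular representation $\lambda_\omega$ twisted by a multiplier $\omega$, the relator acts as a scalar, which is Hypothesis \ref{hyp-A}. We obtain the following.

\begin{corollary}\label{surface}
For every $g\ge2$ and every multiplier $\omega$ of $\Gamma_g$, the Harper operator
\[
\sum_{j=1}^g\big(\lambda_\omega(a_j)+\lambda_\omega(a_j)^*+\lambda_\omega(b_j)+\lambda_\omega(b_j)^*\big)
\]
has purely absolutely continuous spectrum without gaps.
\end{corollary}

These statements compare with earlier work as follows.
\begin{itemize}
\item They exclude Cantor spectrum, and indeed any gap, at every flux. A loss of the fractal structure of Hofstadter's butterfly on hyperbolic lattices was observed numerically in \cite{SUTB}. We do not treat the versions of the problem in \cite{CHMM,MM} that concern differential operators with a freely chosen potential, nor the tilings with $p<8$ or $q<8$.
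\item To our knowledge, absolute continuity is new even at $\theta=0$. For $\Gamma_g$ without a field it was known that the spectrum is an interval, because the reduced $C^*$-algebra has no nontrivial projections (see \cite{Va}), and that there are no eigenvalues \cite{Li}. The singularity of the Green function at the spectral radius was found in \cite{GL}. These results leave room for singular continuous spectrum.
\item Related results are known on trees with finitely many cone types \cite{Ao,KLW,ABS}. Cone types of surface groups go back to \cite{Ca} and were used in \cite{Na,Go} to estimate the spectral radius. Here the recursion between cones keeps all the cycles and is exact. Its unknowns are infinite matrices.
\end{itemize}

In Section 2 an argument from function theory reduces Theorem \ref{main} to a parametrization of the Green function, Theorem \ref{param}. We also introduce there the cones and the algebra. Section 3 contains the recursion and the main estimate. In Section 4 we solve the recursion for all fluxes simultaneously and prove Theorem \ref{param}. All numerical inequalities can be checked with a pocket calculator.

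\section{The function-theoretic part of the proof}

Put $r^2:=\frac{6}{5(q-1)}$. A function $f$ will be called \emph{admissible} if it is holomorphic near the disc $|u|\le r$, real for real $u$, and $f(0)=0$. We then set
\[
[f]:=(1-r^2)\sup_{|u|\le r}|f'|+2r\sup_{|u|\le r}|f|.
\]
Write $C_\mu(z):=\int(z-E)^{-1}d\mu(E)$ and $\C^+:=\{\Im z>0\}$. The next statement is in the spirit of the superconvergence argument of \cite{BV}.

\begin{proposition}\label{abstract}
Let $f,\tilde f$ be admissible, with $[f]<(q-1)/6$ and $[\tilde f]\le(q-1)/2$. Define
\begin{equation}\label{ZF}
Z(u):=\frac1u+(q-1)u+(1-u^2)f(u),\qquad F(u):=\frac{u}{(1-u^2)(1-u\tilde f(u))}.
\end{equation}
Let $\mu$ be a compactly supported probability measure on $\R$ such that $C_\mu(Z(u))=F(u)$ for small $u\neq0$. Then $\mu$ is supported on $[E_-,E_+]$ and has the form \eqref{density}, where
\[
E_+=\min_{0<u\le r}Z(u),\qquad E_-=\max_{-r\le u<0}Z(u).
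\]
\end{proposition}

\begin{proof}
For an admissible $f$ and $|u|\le r$ we have
\begin{equation}\label{imag}
\Im\big((1-u^2)f\big)=(1-|u|^2)\Im f-2\Im u\,\Re(uf),\qquad|\Im f|\le|\Im u|\sup|f'|.
\end{equation}
Since $q-1-r^{-2}=(q-1)/6>[f]$, the number $\Im Z(u)$ has the sign of $\Im u$ on the circle $|u|=r$, and $Z'(\pm r)>0$.

Next, $\sup|\tilde f'|+2r\sup|\tilde f|\le[\tilde f]/(1-r^2)<r^{-2}$. Hence $|u\tilde f|<1$, and $F$ is holomorphic near the closed disc. Apply \eqref{imag} to $1/F=u^{-1}-u-(1-u^2)\tilde f$. It shows that $\Im F$ has the sign of $\Im u$ throughout the disc. Differentiating $1/F$ shows that $F'>0$ on $[-r,r]$.

We locate the critical points of $Z$. For $u^2=r^2e^{i\phi}$,
\[
|(q-1)u^2-1|^2=\tfrac1{25}+\tfrac{12}5(1-\cos\phi),\qquad|1-u^2|^2=(1-r^2)^2+2r^2(1-\cos\phi).
\]
Therefore, on $|u|=r$,
\[
\frac{|u^2((1-u^2)f'-2uf)|}{|(q-1)u^2-1|}\le5r^2[f]<1.
\]
By Rouch\'e's theorem, $u^2Z'$ has exactly two zeros in the disc. Since $Z'(\pm r)>0$ and $Z'<0$ at small real $u$, these zeros are real and simple: $u_-<0<u_+$. Moreover $E_\pm=Z(u_\pm)$.

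Let $U:=\{|u|<r:\ \Im u<0,\ \Im Z(u)>0\}$. On the boundary of the lower half-disc we have $\Im Z\le0$, except at the pole $u=0$. So $Z:U\to\C^+$ is proper. Its degree is one, as is seen from the preimages of $iy$ for large $y$. Denote its inverse by $u(z)$. The identity theorem gives $C_\mu(z)=F(u(z))$ on $\C^+$.

For $E\in\R$, the cluster set of $u(z)$ as $z\to E$ is connected and lies in the finite set $Z^{-1}(E)\cap\{|u|\le r\}$. Thus $u(\cdot)$ extends continuously to $\R$. By Stieltjes inversion, $\mu$ is absolutely continuous with density $-\pi^{-1}\Im F(u(E))$.

If $u(E)$ is real, then $Z'(u(E))\le0$, because $u(E)\in\overline U$. Hence $u(E)\in[u_-,u_+]\setminus\{0\}$. Conversely, every point $u_0$ of this set lies in $\overline U$, so $u_0=u(Z(u_0))$. It follows that $u(E)$ is real exactly on $(-\infty,E_-]\cup[E_+,\infty)$, where the density vanishes. These half-lines are disjoint, since $u(E)$ has opposite signs on them.

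For $E_-<E<E_+$, the point $u(E)$ lies in the open lower half-disc, where $Z'\ne0$ and $\Im F<0$. So the density is analytic and positive there. Near $u_+$ choose a holomorphic coordinate $\eta$, real on the real axis, with $Z-E_+=\eta^2$. Write $F=F_0(\eta^2)+\eta F_1(\eta^2)$. Then $F_1(0)\ne0$, and just below $E_+$ the density equals $\pi^{-1}\sqrt{E_+-E}\,|F_1(E-E_+)|$. The edge $E_-$ is treated in the same way.
\end{proof}

The rest of the paper proves the following statement.

\begin{theorem}\label{param}
Under Hypotheses \ref{hyp-X} and \ref{hyp-A} there are admissible functions $f_\theta,\tilde f_\theta$, jointly continuous in $(\theta,u)$, that satisfy the assumptions of Proposition \ref{abstract} with $\mu=\mu_\theta$. Moreover $|f_\theta(u)|\le0.03\sqrt{q-1}$ for $|u|\le r$.
\end{theorem}

This implies Theorem \ref{main}. Indeed, the vectors $\delta_x$ span $\ell^2(X)$ and all have spectral measure $\mu_\theta$. The assertions on the edges follow from the formulas for $E_\pm$, since the minimum of $u^{-1}+(q-1)u$ on $(0,r]$ is $2\sqrt{q-1}$.

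\medskip
We now build $X$ out of lines. A \emph{spine of type} $t\in\{1,2\}$ is a copy of the path graph $\Z$ with the following marked vertices: the \emph{root} $0$, the \emph{right ports} $\beta_k$ and the \emph{left ports} $\alpha^t_k$, where
\[
\beta_k:=3k-1,\qquad\alpha^t_k:=2-t-k(p-5),\qquad k\ge1.
\]
Below each unmarked vertex of a spine we hang an ordered list of $q-2$ new spines, and below each marked vertex a list of $q-3$. They are the \emph{children} of that vertex, which is their \emph{parent}. The first child in each list has type $1$ and the others have type $2$. The root of each child is joined to its parent by an edge, its \emph{stem}.

Read from left to right, the children of all the vertices of one spine form a doubly infinite sequence, called a \emph{chain}. Any two consecutive members of a chain are joined by a \emph{seam}: for every $k\ge1$, an edge connects the $k$-th right port of the first to the $k$-th left port of the second.

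Start from a vertex $o$ with $q$ children of type $2$, arranged in a cyclic chain and joined by seams. Repeat the construction below every spine, indefinitely. Give the phase $1$ to spine edges and stems. Give the phase $e^{ik\theta}$ to the $k$-th edge of each seam, oriented from left to right.

\begin{lemma}\label{geometry}
The resulting graph is $X$, and these phases satisfy Hypothesis \ref{hyp-A}.
\end{lemma}

\begin{proof}
Every vertex has degree $q$. We attach one face for each seam edge.

For $k\ge2$, the $k$-th face of a seam is bounded by its edges number $k-1$ and $k$ and by two spine segments. Its length is $2+3+(p-5)=p$. The first face is bounded by the first seam edge, the two segments leading to the roots, the two stems and, if the parents differ, the edge between them. The parents differ exactly when the right-hand spine has type $1$. So the length is $1+2+(p-5)+2$ or $1+2+(p-6)+2+1$, again equal to $p$.

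Order the edges at a spine vertex $n$ cyclically: the edge to $n-1$, the stems of its children from left to right, the edge to $n+1$ and, if $n$ is marked, its remaining edge. At $o$ use the cyclic order of the children. The corners of the faces are precisely the pairs of consecutive edges, each occurring once. We therefore have a surface. Orient the $k$-th face of a seam so that it runs through the $k$-th seam edge from left to right. Every edge is then traversed once in each direction, and every face has flux $k\theta-(k-1)\theta=\theta$.

Spine edges and stems form a spanning tree. After collapsing it, the $k$-th face of a seam kills its $k$-th edge in the fundamental group, by induction on $k$. So the surface is simply connected. Make each face a regular hyperbolic $p$-gon with angles $2\pi/q$. We get a complete simply connected surface of curvature $-1$, which is the hyperbolic plane tiled by $\{p,q\}$.
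\end{proof}

The \emph{cone} of a spine is the subgraph induced by the spine and all its descendants. Together with its phases, it depends only on the type $t$, and we denote it by $X_t$.

It remains to introduce the algebra. The \emph{position} $\pi(\cdot)\in\Z$ of a spine vertex $n$ is $n$, and that of a child is the position of its parent. The children of $o$ all have position $0$. For matrices indexed by vertices or by children, set
\[
\|M\|:=\max_\pm\,\sup_i\sum_j|M(i,j)|\,2^{\pm(\pi(i)-\pi(j))}.
\]
This norm is complete and submultiplicative, and it dominates the row-sum norm $\|M\|_\infty$. Like the norm used in \cite{AMP}, it ignores phases. Write $|M|$ for the matrix of absolute values, and put $D(m,n):=2^{-|m-n|}$. Since $D(m,n)=\min_\pm2^{\pm(m-n)}$, every matrix on $\Z$ satisfies, entrywise,
\begin{equation}\label{MD}
|M|\,D\le\|M\|\,D.
\end{equation}

\section{An affiliation result for the cones}

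We first derive a closed equation for the compressions of the cone resolvents to their spines. We use the normalization of the Ihara--Bass formula \cite{Ba}. For a subgraph $Y\subset X$ with magnetic adjacency operator $H_Y$, and for complex numbers $u,h$, put
\[
M_Y:=1+h+\frac{u^2\deg_Y-uH_Y}{1-u^2}.
\]
For $Y=\Z$ this equals $P^{-1}+h$, where $P(m,n):=u^{|m-n|}$. For $Y=X$,
\begin{equation}\label{MX}
M_X=\frac u{1-u^2}\,(z-H_\theta),\qquad z=\frac1u+(q-1)u+(1-u^2)\frac hu.
\end{equation}

Let $G=(G^1,G^2)$ be a pair of matrices on $\Z$. Given a chain, let $\mathbf G$ be the direct sum over its members of the matrices $G^t$ of the corresponding types. The subscripts $0$ and $\Pi$ will denote restriction to the roots and to the ports. Let $K$ be the magnetic adjacency matrix of the seam edges of the chain. It acts on the ports, and $K=K^*=K^{-1}$. Define matrices indexed by the members of the chain:
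\begin{equation}\label{S}
S_0:=\mathbf G_{00}-1,\qquad
S_j:=u^j\,\mathbf G_{0\Pi}K\big((\mathbf G_{\Pi\Pi}-1)K\big)^{j-1}\mathbf G_{\Pi0}\quad(j\ge1),\qquad S:=\sum_{j\ge0}S_j.
\end{equation}
Let $J(i,n)=1$ if $n$ is the parent of $i$, and $J(i,n)=0$ otherwise. Put
\begin{equation}\label{W}
W:=u^2J^*S(1+u^2S)^{-1}J-h.
\end{equation}
For the chain below a spine of type $t$, this is a matrix $W^t$ on $\Z$. For the cyclic chain below $o$, it is a number $W^o$. Finally, set
\[
\Psi_h(G):=\big((P^{-1}-W^1)^{-1},\,(P^{-1}-W^2)^{-1}\big).
\]

\begin{lemma}\label{recursion}
Let $u\ne0$ be small and $|h|\le|u|$. Let $G^t$ be the compression of $M_{X_t}^{-1}$ to the spine. Then $G=\Psi_h(G)$ and $M_X^{-1}(o,o)=(1-W^o)^{-1}$.
\end{lemma}

\begin{proof}
All the operators $M_Y$ are $1+O(u)$, both on $\ell^2$ and in the row-sum norm, so they are invertible by Neumann series.

Removing the spine from $X_t$ leaves the cones of its children, joined by seams. The seams add $(u^2-uK)/(1-u^2)=-(1+u^{-1}K)^{-1}$ on the ports to the direct sum of the operators of these cones. By the resolvent identity, the root block of the inverse becomes
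\[
\mathbf G_{00}+\mathbf G_{0\Pi}\big(1+u^{-1}K-\mathbf G_{\Pi\Pi}\big)^{-1}\mathbf G_{\Pi0}=1+S.
\]
Put $\lambda:=u^2/(1-u^2)$. The stems add $\lambda$ at the roots, $\lambda J^*J$ on the spine, and the off-diagonal blocks $-uJ/(1-u^2)$ and $-uJ^*/(1-u^2)$. The Schur complement of $M_{X_t}$ on the spine is therefore
\[
P^{-1}+h-J^*\Big[\frac{u^2}{(1-u^2)^2}\big((1+S)^{-1}+\lambda\big)^{-1}-\lambda\Big]J.
\]
The bracket equals $\lambda\big((1+S)(1+u^2S)^{-1}-1\big)=u^2S(1+u^2S)^{-1}$. This proves the first assertion. For the second, replace the spine by the single vertex $o$ and $P$ by $1$.
\end{proof}

If $h$ is held fixed, an error in $G^t(0,0)$ enters $W$ multiplied by about $qu^2$, which is of order one near the spectrum. But \eqref{MX} imposes only one relation between $u$, $h$ and $z$. We use the remaining freedom to cancel this term.

If two consecutive members $i,i+1$ of a chain have types $t,t'$, then
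\begin{align*}
S_1(i,i+1)&=\tau^+_{tt'}:=u\sum_{k\ge1}e^{ik\theta}\,G^t(0,\beta_k)\,G^{t'}(\alpha_k^{t'},0),\\
S_1(i+1,i)&=\tau^-_{tt'}:=u\sum_{k\ge1}e^{-ik\theta}\,G^{t'}(0,\alpha_k^{t'})\,G^t(\beta_k,0).
\end{align*}
Put $\rho_t:=u^2(G^t(0,0)-1)$ and $\sigma_t:=u^2(\tau^+_{t2}+\tau^-_{t2})$. On a spine, the matrix $u^2J^*(S_0+S_1)J$ is tridiagonal.Its off-diagonal entries are $u^2\tau^\pm_{21}$. Its diagonal entry at a vertex with $c$ children is $\rho_1+\sigma_1+(c-1)\rho_2+(c-2)\sigma_2$. We choose for $h$ the mean of the two possible diagonal values:
\begin{equation}\label{h}
h(G):=\rho_1+\sigma_1+(q-\tfrac72)\rho_2+(q-\tfrac92)\sigma_2,\qquad\Phi(G):=\Psi_{h(G)}(G).
\end{equation}

The estimates will hold on a disc of radius $R$, where
\begin{equation}\label{radii}
R^4:=\frac{0.24}{q-2},\qquad R\le R_0:=5^{-1/2},\qquad qR^4\le0.32,\qquad
\frac{r^2}{R^2}=\frac{\sqrt{6(q-2)}}{q-1}\le\frac67.
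\end{equation}

\begin{definition}\label{class}
Let $\K$ be the set of pairs $G=(G^1,G^2)$ of matrix-valued functions of $(\theta,u)\in\T\times\{|u|<R\}$ with the following properties. The entries are jointly continuous and holomorphic in $u$, we have $G^t(\theta,\bar u)=G^t(\theta,u)^*$, and
\[
|G^t(n,n)-1|\le s:=0.029,\qquad|G^t(m,n)|\le\gamma_{|m-n|}\quad(m\ne n).
\]
Here $\gamma_1:=0.5$, $\gamma_2:=0.22$ and $\gamma_k:=0.101\cdot2^{3-k}$ for $k\ge3$.
\end{definition}

\begin{lemma}\label{chain}
Let $G\in\K$. For each of the three chains the series $S$ converges, and
\begin{gather}
|\tau^\pm_{21}|\le0.022,\qquad|\tau^\pm_{t2}|\le0.0101,\label{tau}\\
\|S_2\|\le0.022|u|^2,\qquad\|J^*S_2J\|\le0.011\,q|u|^2,\qquad\sum_{j\ge3}\|S_j\|\le0.0033|u|^2,\label{Sj}\\
\|S\|\le0.089,\qquad\|S^2(1+u^2S)^{-1}\|\le0.0081.\label{Stotal}
\end{gather}
\end{lemma}

\begin{proof}
We have $|\alpha_k^1|\ge3k-1$ and $|\alpha^2_k|\ge3k$. Hence
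\[
|\tau^\pm_{21}|\le R_0\big(\gamma_2^2+\tfrac{64}{63}\gamma_5^2\big),\qquad
|\tau^\pm_{t2}|\le R_0\big(\gamma_2\gamma_3+\tfrac{64}{63}\gamma_5\gamma_6\big),
\]
which gives \eqref{tau}.

Call a port \emph{inner} if its index is $k=1$, and \emph{outer} otherwise. The matrix $|K|$ is a permutation preserving these two classes. Distinct ports of a spine are at distance at least $3$. Inner ports are at distance at least $2$ from the root, and outer ports at distance at least $5$.

Split $\mathbf G_{\Pi\Pi}-1$ into four blocks according to the two classes, inner ports first. The row-sum norms of the blocks are bounded by
\[
\begin{pmatrix}s+\gamma_4&\frac87(\gamma_3+\gamma_7)\\[2pt]\gamma_3+\gamma_7&s+\frac{16}7\gamma_3\end{pmatrix}
\le T:=\begin{pmatrix}0.08&0.123\\0.108&0.26\end{pmatrix}.
\]
For the blocks of $\mathbf G_{0\Pi}$ and $\mathbf G_{\Pi0}$ the corresponding bounds are
\[
(2\gamma_2,\tfrac{16}7\gamma_5)\le\ell:=(0.44,\,0.058),\qquad(\gamma_2,\gamma_5)^{\top}\le v:=(0.22,\,0.026)^\top.
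\]
Thus $\|S_j\|_\infty\le|u|^j\,\ell T^{j-1}v$. Direct multiplication gives
\[
\ell Tv\le0.011,\qquad\ell T^2v\le0.003,\qquad T^3v\le0.32\,T^2v.
\]
Consequently $\|S_2\|_\infty\le0.011|u|^2$, and $\|S_j\|_\infty\le0.003\cdot0.32^{j-3}|u|^j$ for $j\ge3$.

We now insert the weights. The matrix $S_j$ connects members at most $j$ places apart in the chain, and every parent has at least five children. So the weight is at most $2^{\lceil j/5\rceil}$, which for $j\ge3$ is at most $2\cdot1.26^{j-3}$. This gives the first bound in \eqref{Sj}, and also the third:
\[
\sum_{j\ge3}\|S_j\|\le\frac{0.006\,R_0}{1-1.26\cdot0.32\,R_0}\,|u|^2\le0.0033|u|^2.
\]
A row of $J^*S_2J$ on a spine collects at most $q-2$ rows of $S_2$. For either sign in the norm, only two of these rows can meet the weight $2$, and the others meet only weights at most $1$. At $o$ there are $q$ rows and no weights. This gives the second bound in \eqref{Sj}.

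Finally, at most one of the two neighbours of a child has a different parent. So $\|S_1\|\le2\cdot0.022+0.0101=0.0541$, and
\[
\|S\|\le0.029+0.0541+0.2\,(0.022+0.0033)\le0.089.
\]
The second bound in \eqref{Stotal} follows by a Neumann series.
\end{proof}

We can now prove the main estimate.

\begin{proposition}\label{affiliation}
For $G\in\K$, the inverses defining $\Phi(G)$ exist in the algebra with norm $\|\cdot\|$, with bounds uniform in $\theta\in\T$ and $|u|<R$. Moreover $\Phi(\K)\subset\K$.
\end{proposition}

\begin{proof}
Fix $t$ and write $W=W^t$, with $h=h(G)$. Then $W=V+N$, where
\[
V:=u^2J^*(S_0+S_1)J-h,\qquad
N:=u^2\sum_{j\ge2}J^*S_jJ-u^4J^*S^2(1+u^2S)^{-1}J.
\]
By \eqref{h}, the tridiagonal matrix $V$ has diagonal entries $\pm(\rho_2+\sigma_2)/2$. By \eqref{tau}, its diagonal and off-diagonal entries are bounded respectively by
\[
w_0:=0.1\,(0.029+0.0202)=0.00492,\qquad w_1:=0.2\cdot0.022=0.0044.
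\]
Since $\|J\|=1$ and $\|J^*\|\le q-2$, Lemma \ref{chain} and \eqref{radii} give
\[
\|N\|\le0.32\cdot0.011+0.24\,(0.0033+0.0081)\le0.0063.
\]
Hence
\begin{equation}\label{Wnorm}
\|W\|\le w_0+\tfrac52w_1+0.0063\le w:=0.0223.
\end{equation}

Let $P_0(m,n):=R_0^{|m-n|}$, so that $|P|\le P_0\le D$. Summing geometric series, we find
\[
Q:=P_0D=DP_0=aD-bP_0,
\]
where
\[
a=\|P_0\|=\frac1{1-2R_0}+\frac{R_0}{2-R_0}=9.7601\ldots,\qquad
b=\frac{2R_0}{1-2R_0}-\frac{R_0}{2-R_0}=8.1841\ldots
\]
Write $Q_k:=Q(0,k)$. Then
\[
Q_0\le1.577,\quad Q_1\le1.221,\quad Q_2\le0.804,\quad Q_3\le0.489,\quad(P_0Q)(0,0)=aQ_0-\tfrac32b\le3.11.
\]
Since $aw<1$, the series
\[
G':=(P^{-1}-W)^{-1}=\sum_{j\ge0}(PW)^jP
\]
converges in norm, uniformly in $(\theta,u)$.

Put $c:=(1-wQ_0)^{-1}$ and $\varepsilon:=cw\le0.0232$. If a matrix $B$ satisfies $|B|\le cD$, then \eqref{MD} and $1-\varepsilon b>0$ give
\[
|P+PWB|\le P_0+\varepsilon Q=(1-\varepsilon b)P_0+\varepsilon aD\le(1+\varepsilon Q_0)D=cD.
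\]
By induction on the partial sums, $|G'|\le cD$. It follows that
\begin{equation}\label{GP}
|G'-P|\le\varepsilon Q.
\end{equation}
The entries of $G'$ at distance $k$ from the diagonal are thus bounded by
\[
R_0^k+\varepsilon Q_k=(1-\varepsilon b)R_0^k+\varepsilon a2^{-k}.
\]
For $k=1,2,3$ this is at most $0.476$, $0.219$, $0.1008$. It is divided by at least $2$ whenever $k$ increases by one. So it is at most $\gamma_k$ for every $k\ge1$.

For the diagonal we use $G'-P=PVP+PNP+PW(G'-P)$. By \eqref{MD}, $|W|Q\le wQ$. Together with \eqref{GP}, this yields
\begin{align*}
|G'(n,n)-1|&\le\frac{1+R_0^2}{1-R_0^2}\,w_0+\frac{4R_0}{1-R_0^2}\,w_1+Q_0\|N\|+w\varepsilon\,(P_0Q)(0,0)\\
&\le0.00738+0.00984+0.00994+0.00161<0.029.
\end{align*}

All the sums defining an entry converge uniformly in $(\theta,u)$, so continuity and holomorphy are preserved. The symmetry under $u\mapsto\bar u$ is preserved because $K=K^*$ and $\tau^+_{tt'}(\bar u)=\overline{\tau^-_{tt'}(u)}$.
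\end{proof}

\section{A continuous field of Green functions}

In this section we prove Theorem \ref{param}. We first construct one fixed point of $\Phi$, defined for all fluxes and on the whole disc. We then identify it with the true resolvents near $u=0$.

Write $\|G\|_\infty:=\max_t\|G^t\|_\infty$. Elements of $\K$ satisfy $\|G-1\|_\infty\le2$ at every $(\theta,u)$. On this ball, for small $u$ and $|h|,|h'|\le|u|$, formulas \eqref{S}, \eqref{W} and \eqref{h} give
\begin{equation}\label{Lip}
\begin{gathered}
\|\Psi_h(G)-\Psi_{h'}(G')\|_\infty\le C\big(|u|^2\|G-G'\|_\infty+|h-h'|\big),\\
|h(G)|\le C|u|^2,\qquad|h(G)-h(G')|\le C|u|^2\|G-G'\|_\infty,
\end{gathered}
\end{equation}
with $C$ depending only on $q$.

\begin{proposition}\label{fixed}
There is $G\in\K$ with $\Phi(G)=G$. The associated functions $h=h(G)$ and $W^o$ have the following properties:
\begin{enumerate}
\item they are jointly continuous, holomorphic in $|u|<R$, and real for real $u$;
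\item they vanish to order at least $8$ at $u=0$;
\item $|h|\le\kappa|u|^2$ with $\kappa:=0.029\,(q-\frac52)+0.0202\,(q-\frac72)$, and $|W^o|\le0.06$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $G,G'\in\K$, and suppose that all entries of $G-G'$ vanish to order $\nu$ at $u=0$. The Schwarz lemma, applied to each entry, gives
\[
\|G-G'\|_\infty\le4\,(|u|/R)^\nu.
\]
By \eqref{Lip}, the entries of $\Phi(G)-\Phi(G')$ then vanish to order $\nu+2$.

Start from $G_0:=(P,P)\in\K$ and set $G_{n+1}:=\Phi(G_n)$. By Proposition \ref{affiliation} all the $G_n$ lie in $\K$, so $\|G_{n+1}-G_n\|_\infty\le4(|u|/R)^{2n}$. The sequence converges, uniformly in $\theta$ and locally uniformly in $u$, to some $G\in\K$. The difference $\Phi(G)-G$ vanishes to every order at $u=0$, so it is zero. Property 1 follows from Definition \ref{class} and Lemma \ref{chain}.

To prove 2, suppose that the entries of $W^1,W^2$ vanish to order $\nu\ge2$. This is true for $\nu=2$. Then $G^t-P=O(u^\nu)$. Since ports are at distance at least $2$ from the root, we get
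\[
S_0=O(u^\nu),\qquad S_1=O(u^5),\qquad\sum_{j\ge2}S_j=O(u^6).
\]
Thus $W^t=O(u^{\min(\nu+2,7)})$, and by repetition we may take $\nu=7$. Now $|\alpha_k^2|\ge3$ gives $\tau^\pm_{t2}=O(u^6)$. Hence $\sigma_t=O(u^8)$ and $\rho_t=O(u^9)$, so $h=O(u^8)$. The cyclic chain contains only spines of type $2$. For it $S=O(u^6)$, and so $W^o=O(u^8)$.

The bound on $h$ in 3 follows from \eqref{h} and \eqref{tau}. At $o$ we have
\[
u^2J^*(S_0+S_1)J-h=q(\rho_2+\sigma_2)-h=\tfrac72\rho_2-\rho_1+\tfrac92\sigma_2-\sigma_1.
\]
Lemma \ref{chain} and $qR^4\le0.32$ therefore give
\[
|W^o|\le0.2\,(4.5\cdot0.029+5.5\cdot0.0202)+0.32\,(0.022+0.0033+0.0081)\le0.06.\qedhere
\]
\end{proof}

We define the admissible functions
\[
f_\theta(u):=h/u,\qquad\tilde f_\theta(u):=W^o/u,
\]
and let $Z,F$ be given by \eqref{ZF}.

\begin{corollary}\label{identify}
For small $u\ne0$ we have $C_{\mu_\theta}(Z(u))=F(u)$.
\end{corollary}

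\begin{proof}
Fix such a $u$, and freeze $h$ at the value given by Proposition \ref{fixed}. Both $G(\theta,u)$ and the pair of compressed resolvents in Lemma \ref{recursion} are fixed points of $\Psi_h$ in the ball $\|G-1\|_\infty\le2$. By \eqref{Lip} they coincide. Lemma \ref{recursion} and \eqref{MX} now give
\[
\langle\delta_o,(Z(u)-H_\theta)^{-1}\delta_o\rangle=\frac u{1-u^2}\,\frac1{1-W^o}=F(u).\qedhere
\]
\end{proof}

It remains to estimate the derivatives.

\begin{lemma}\label{final}
We have $[f_\theta]<(q-1)/6$ and $[\tilde f_\theta]\le(q-1)/2$. Also $|f_\theta|\le0.03\sqrt{q-1}$ on $|u|\le r$.
\end{lemma}

\begin{proof}
Put $\xi:=r/R$, so that $\xi^2\le6/7$. Let $\psi$ be holomorphic in $|u|<R$, vanish to order $7$ at the origin, and satisfy $|\psi|\le LR$. Write $\psi(u)=LR\,x^7\varphi(x)$ with $x=u/R$ and $|\varphi|\le1$.

The Schwarz--Pick inequality states that $|\varphi'|\le(1-|\varphi|^2)/(1-|x|^2)$. For $|x|\le\xi$ we have $|x|/(1-|x|^2)\le\sqrt{42}$. Hence
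\[
|\psi'(u)|\le L\xi^6\big(7|\varphi|+\sqrt{42}\,(1-|\varphi|^2)\big)\le L\xi^6\Big(\sqrt{42}+\frac{49}{4\sqrt{42}}\Big)\le8.38\,L\xi^6.
\]
Since also $|\psi(u)|\le Lr\xi^6$, we obtain
\begin{equation}\label{pick}
[\psi]\le L\xi^6\,(8.38-6.38r^2).
\end{equation}

For $\psi=\tilde f_\theta$ we may take $L=0.06/R^2\le0.06/r^2=0.05\,(q-1)$. This gives $[\tilde f_\theta]\le(q-1)/2$.

For $\psi=f_\theta$ we take $L=\kappa$, and we must show that
\[
\Lambda(q):=\frac{\kappa\,\xi^6\,(8.38-6.38r^2)}{q-1}<\frac16.
\]
At $q=8$ we have $\kappa=0.2504$, $\xi^6=216/343$ and $r^2=6/35$. So $\Lambda(8)<1.149/7<1/6$. For real $q\ge8$ we have
\[
\kappa'/\kappa\le\frac1{q-3},\qquad\xi^6=\frac{(6(q-2))^{3/2}}{(q-1)^3},
\]
and therefore
\[
(q-1)\frac{\Lambda'(q)}{\Lambda(q)}\le\frac{q-1}{q-3}+\frac{3(q-1)}{2(q-2)}-4+\frac{6.38r^2}{8.38-6.38r^2}\le1.4+1.75-4+0.16<0.
\]
Thus $\Lambda(q)<1/6$ for all $q\ge8$.

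Finally, $8.38-6.38r^2\ge7.28$. So on $|u|\le r$,
\[
|f_\theta|\le\kappa r\xi^6\le\frac{r(q-1)}{6\cdot7.28}\le0.03\sqrt{q-1}.\qedhere
\]
\end{proof}

Proposition \ref{fixed}, Corollary \ref{identify} and Lemma \ref{final} together give Theorem \ref{param}, and hence Theorem \ref{main}.

\begin{thebibliography}{99}

\bibitem{Ao} K. Aomoto, Point spectrum on a quasihomogeneous tree, \emph{Pacific J. Math.} \textbf{147} (1991), 231--242.

\bibitem{AMP} N. Athmouni, M. M\u antoiu and R. Purice, On the continuity of spectra for families of magnetic pseudodifferential operators, \emph{J. Math. Phys.} \textbf{51} (2010), 083517.

\bibitem{AJ} A. Avila and S. Jitomirskaya, The Ten Martini Problem, \emph{Ann. of Math.} \textbf{170} (2009), 303--342.

\bibitem{AK} A. Avila and R. Krikorian, Reducibility or nonuniform hyperbolicity for quasiperiodic Schr\"odinger cocycles, \emph{Ann. of Math.} \textbf{164} (2006), 911--940.

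\bibitem{ABS} N. Avni, J. Breuer and B. Simon, Periodic Jacobi matrices on trees, \emph{Adv. Math.} \textbf{370} (2020), 107241.

\bibitem{Ba} H. Bass, The Ihara--Selberg zeta function of a tree lattice, \emph{Internat. J. Math.} \textbf{3} (1992), 717--797.

\bibitem{BV} H. Bercovici and D. Voiculescu, Superconvergence to the central limit and failure of the Cram\'er theorem for free random variables, \emph{Probab. Theory Related Fields} \textbf{103} (1995), 215--222.

\bibitem{Ca} J. W. Cannon, The combinatorial structure of cocompact discrete hyperbolic groups, \emph{Geom. Dedicata} \textbf{16} (1984), 123--148.

\bibitem{CHMM} A. L. Carey, K. C. Hannabuss, V. Mathai and P. McCann, Quantum Hall effect on the hyperbolic plane, \emph{Comm. Math. Phys.} \textbf{190} (1998), 629--673.

\bibitem{Go} S. Gou\"ezel, A numerical lower bound for the spectral radius of random walks on surface groups, \emph{Combin. Probab. Comput.} \textbf{24} (2015), 838--856.

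\bibitem{GL} S. Gou\"ezel and S. P. Lalley, Random walks on co-compact Fuchsian groups, \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} \textbf{46} (2013), 129--173.

\bibitem{KLW} M. Keller, D. Lenz and S. Warzel, On the spectral theory of trees with finite cone type, \emph{Israel J. Math.} \textbf{194} (2013), 107--135.

\bibitem{La} Y. Last, Zero measure spectrum for the almost Mathieu operator, \emph{Comm. Math. Phys.} \textbf{164} (1994), 421--432.

\bibitem{Li} P. A. Linnell, Division rings and group von Neumann algebras, \emph{Forum Math.} \textbf{5} (1993), 561--576.

\bibitem{MM} M. Marcolli and V. Mathai, Twisted index theory on good orbifolds, I: noncommutative Bloch theory, \emph{Commun. Contemp. Math.} \textbf{1} (1999), 553--587.

\bibitem{Na} T. Nagnibeda, An upper bound for the spectral radius of a random walk on surface groups, \emph{J. Math. Sci.} \textbf{96} (1999), 3542--3549.

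\bibitem{Ra} S. Rayan, Beyond $K$-theory: geometry and holomorphy in hyperbolic band theory, arXiv:2608.01596.

\bibitem{SUTB} A. Stegmaier, L. K. Upreti, R. Thomale and I. Boettcher, Universality of Hofstadter butterflies on hyperbolic lattices, \emph{Phys. Rev. Lett.} \textbf{128} (2022), 166402.

\bibitem{Su} T. Sunada, A discrete analogue of periodic magnetic Schr\"odinger operators, \emph{Contemp. Math.} \textbf{173} (1994), 283--299.

\bibitem{Va} A. Valette, \emph{Introduction to the Baum--Connes Conjecture}, Birkh\"auser, Basel, 2002.

\end{thebibliography}

\end{document}
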